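\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}\newcommand{\g}{\mathfrak{g}}\newcommand{\p}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\loc}{\mathrm{loc}}\newcommand{\pol}{\mathrm{pol}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
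\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\title{Jannsen's conjecture for powers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the positive-twist half of Jannsen's vanishing conjecture, in all degrees, for all powers of an elliptic curve over a totally real field. The coefficient prime $p\geq5$ can be any ordinary prime at which the mod $p$ image contains $\SL_2(\F_p)$; it does not have to grow with the power. As a corollary, Kim's dimension conjecture for Selmer varieties holds at such primes of good reduction for punctured non-CM elliptic curves over $\Q$. We show that a counterexample would give a non-unitary classical point on a Hida family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Ja}, Jannsen predicted that the \'etale cohomology of a variety over a number field has no Galois cohomology in degree two, except in a short range of Tate twists. In this paper, we prove this for the twists above that range when the variety is a power of an elliptic curve and the prime is ordinary with large image.

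\subsection{Jannsen's conjecture and earlier results}

Let $X$ be a smooth projective variety over a number field $F$. Let $S$ be a finite set of places containing those above $p$ and those of bad reduction. The conjecture is that
\[
H^2\big(G_{F,S},H^i(X_{\overline F},\Q_p(n)))=0\qquad\text{if (a) } n>i+1\text{, or (b) } 2n<i+1.
\]
Part (b) contains Leopoldt's conjecture, and we say nothing about it. Part (a) gives $H^1$ the dimension predicted by the conjectures of Beilinson and Bloch--Kato. The closest results known to us are these.
\begin{enumerate}[leftmargin=2em]
\item For $i=0$, part (a) is a theorem of Soul\'e \cite{So}.
\item For a CM elliptic curve and $i=1$, it holds at regular primes, and at a given prime for almost all $n$, by work of Soul\'e and Wingberg. See \cite[\S1.1.4]{Kings}, and \cite{Ba} for Hecke characters.
\item For an elliptic curve over $\Q$, a given prime and $i=1$, it holds for almost all $n$, by Kato's theorem \cite[Thm.~12.4]{Kato}.
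\end{enumerate}
The statements for almost all $n$ come from Iwasawa theory and do not identify the exceptions. The Euler system behind (3) is not available for general symmetric powers.

\subsection{Main results}

Throughout, $F$ is totally real and $p\geq5$.

\begin{thm}\label{thm:A}
Let $A/F$ be an elliptic curve with good ordinary or multiplicative reduction at every place above $p$. Assume that the image of $G_F$ on $A[p]$ contains $\SL_2(\F_p)$. Then
\[
H^2\big(G_{F,S},H^i(A^r_{\overline F},\Q_p(n)))=0
\]
for all $r$, all $i$, and all $n>i+1$.
\end{thm}

For a non-CM curve over $\Q$, the hypotheses hold for a set of primes of density one. We deduce the theorem in \S\ref{subsec:ell} from a more general one. We call a representation \emph{ordinary} if, at each place above $p$, it has a stable full flag whose graded pieces have strictly increasing Hodge--Tate weights. Our convention is that $\Q_p(-1)$ has weight $1$.

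\begin{thm}\label{thm:B}
Let $W$ be the $p$-adic representation of $G_{F,S}$ attached to a regular algebraic cuspidal automorphic representation of $\GL_w(\mathbb A_F)$, with $w\geq2$. Assume that
\begin{enumerate}[leftmargin=2em]
\item $W$ has a perfect $(-1)^m$-symmetric pairing into $\overline\Q_p(-m)$, for some $m$;
\item $W$ is strongly irreducible, that is, irreducible on every open subgroup;
\item $W$ is ordinary, and its Hodge--Tate weights are positive;
\item for some $g\in G_{F(\zeta_p)}$, the polynomial $(X-1)^2\det(X-g\mid\overline W)$ over $\overline\F_p$ has at least three distinct roots and is not a $p$-th power.
\end{enumerate}
Then $H^2(G_{F,S},W^\vee(1))=0$.
\end{thm}
\begin{proof}
See \S\ref{subsec:proofB}.
\end{proof}

\begin{rem}
We allow $\overline W$ to be reducible and $w$ to be much larger than $p$. Both are needed for Theorem \ref{thm:A}. Our method does not reach supersingular primes or the boundary twist $n=i+1$.
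\end{rem}

\subsection{Application to Selmer varieties}

Kim conjectured that, at large depth, the global Selmer variety of a hyperbolic curve has smaller dimension than the local one \cite{Kim1}. This implies that the Chabauty--Kim locus is finite. He proved such an inequality for punctured CM elliptic curves \cite{Kim2}, and explained in \cite{Kim1} how the general case follows from Jannsen's conjecture. That deduction uses unboundedly many degrees $i$ at a single prime, which is what Theorem \ref{thm:A} provides.

\begin{cor}\label{cor:Kim}
Let $A/\Q$ and $p$ be as in Theorem \ref{thm:A}, with good reduction at $p$. Let $U_n$ be the $n$-step quotient of the $\Q_p$-unipotent fundamental group of $A\setminus\{0\}$. Then
\[
\dim H^1_f(G_{\Q,S},U_n)<\dim U_n^{\mathrm{dR}}/\mathrm{Fil}^0\qquad\text{for all large }n.
\]
\end{cor}

\subsection{Method of proof}

Ribet's method produces Selmer classes from irreducible families through a reducible point (see \cite{BC1}). We argue in the opposite direction. In \S\ref{sec:deform}, we use a hypothetical class to deform $1\oplus W\oplus\epsilon^{-m}$ to an irreducible ordinary family. In \S\S\ref{sec:interp}--\ref{sec:patch}, we show that this family, tensored if necessary with a two-dimensional representation, lies in a Hida family after base change. The reducible point is then classical, and its Satake parameters contradict unitarity.

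The residual representation is reducible, and the lifting theorems of \cite{Th15,ANT} do not apply to it. Our main technical result, Theorem \ref{thm:lift}, replaces them. To prove it, we join the given representation to an automorphic one by an approximate path, built with Shafarevich's theorem. Newton's method then makes the path exact in a patched deformation ring.

We borrow several ideas. Connectedness theorems and patching at one-dim\-ens\-ional primes go back to Skinner--Wiles \cite{SW} and Pan \cite{Pan}. Patched Galois groups are used by Dotto--Thorne \cite{DT}, who also record Pan's remark that one can work at primes lying over the closed point of the local deformation ring. Congruences modulo high powers of $p$ replace residual hypotheses in \cite{FKP,Th26}. Our use of traces in Lemma \ref{lem:field} is close to an argument in \cite{Th22}. We use Taylor's method of avoiding Ihara's lemma \cite{Tay}. We express the ordinary condition on a pseudorepresentation by the vanishing of products, as in \cite{CS,WWE} and, in higher rank, \cite{ACC}.

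\subsection{Notation and conventions}

We write $\epsilon$ for the cyclotomic character and $\omega$ for its reduction. The coefficient field $E/\Q_p$ is finite, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $k$; we enlarge it as needed. A \emph{determinant} is meant in the sense of \cite{Ch}. An element $x$ of the group algebra is \emph{null} for a determinant if $\tr(xg)=0$ for all $g$. An absolutely irreducible representation kills the null elements of its determinant.

We freely use totally real solvable extensions with prescribed completions at finitely many places, linearly disjoint from a given finite extension \cite[Lem.~4.1.2]{CHT}.

\section{Polarized representations and Hida families}

In this section, we recall the automorphic input.

\subsection{Polarized representations}

Let $K/F$ be a CM extension with quadratic character $\delta$, in which the places above $p$ split. Above each split place we fix a place of $K$. Let $\cG_N=(\GL_N\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite[\S2.1]{CHT}.

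A \emph{polarized representation} is a homomorphism $r:G_F\to\cG_N(R)$ with totally odd multiplier and $r^{-1}(\cG_N^0)=G_K$. It amounts to a representation of $G_K$ together with a symmetric pairing with its complex conjugate. Irreducibility and determinants refer to $r|_{G_K}$, and lifts have fixed multiplier. The module $\ad r=M_N(R)$ is self-dual, and $G_F$ acts on its scalars by $\delta$. The $(-1)$-eigenspace of a complex conjugation $c$ on it has rank $N(N+1)/2$.

Suppose that a representation $\rho$ of $G_F$ has a perfect $(-1)^m$-symmetric pairing into $R(-m)$. Then the pairing $(x,cy)$ defines a polarized representation $\rho^\pol$, which factors through $(\rho,\epsilon^{-m},\delta)$. This construction respects tensor products.

We call $r$ \emph{triangular} if, for each $v\mid p$, it comes with characters $\psi_{v,1},\dots,\psi_{v,N}$ that are the graded pieces, in order, of a $G_v$-stable flag. This is a closed condition in families. It implies
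\begin{equation}\label{eq:prod}
(r(\sigma_1)-\psi_{v,1}(\sigma_1))\cdots(r(\sigma_N)-\psi_{v,N}(\sigma_N))=0\qquad(\sigma_i\in I_v).
\end{equation}
Conversely, work over a field, and suppose that the $\psi_{v,i}|_{I_v}$ are distinct and are the constituents of $r|_{I_v}$. Then \eqref{eq:prod} gives a flag, spanned by the images of the partial products. This flag is unique, and hence $G_v$-stable.

\begin{lem}\label{lem:strong}
Let $H\subset G_{K,S}$ be the intersection of the finitely many open subgroups of index at most $N$. Let $r$ be triangular over $\overline\Q_p$, with $\psi_{v,i}/\psi_{v,j}$ of infinite order for some $v$ and all $i\ne j$. If $r|_H$ is irreducible, then $r$ is strongly irreducible.
\end{lem}
\begin{proof}
On an open normal subgroup, $r$ is multiplicity free. Its summands are permuted by $G_K$, so each is stable under $H$.
\end{proof}

\subsection{Hida families}\label{subsec:hida}

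Suppose that $N$ and $[F:\Q]$ are even and that $K/F$ is unramified at all finite places. Consider the unitary group in $N$ variables that is compact at infinity and quasi-split at all finite places. A \emph{level} is an open compact subgroup away from $p$ that is hyperspecial at the inert places and has a factor of pro-order prime to $p$.

Let $M$ be the dual of the space of ordinary forms of a given level with coefficients in $E/\cO$. It is a module over the Iwasawa algebra $\Lambda^+$ of the pro-$p$ part of $\prod_{v\mid p}(\cO_{F_v}^\times)^N$. Let $\bT$ be the $\Lambda^+$-algebra generated by the unramified Hecke operators at split places. We use the following facts from \cite[\S2]{Ge} and \cite[\S\S2, 4]{Th15}.
\begin{enumerate}[label=(H\arabic*),leftmargin=3em]
\item The module $M$ is finite free over $\Lambda^+$. A normal sublevel whose quotient is an abelian $p$-group $\Delta$ gives a free $\Lambda^+[\Delta]$-module with coinvariants $M$.
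\item The ring $\bT$ is reduced and carries a conjugate self-dual determinant of $G_K$ with multiplier $\epsilon^{1-N}$. At a Zariski dense set of classical points, this is the determinant of a triangular representation, with inertial characters given by $\Lambda^+$, that satisfies local--global compatibility at the split places.
\item A point of $\bT$ whose inertial characters are Hodge--Tate with strictly increasing weights is classical.
\end{enumerate}
A triangular $r$ is \emph{pro-automorphic} if its determinant and inertial characters come from a point of $\bT$. For strongly irreducible $r$, this is preserved by solvable base change, by the density of classical points.

\begin{lem}\label{lem:frame}
Let $\Phi$ be a free profinite group of finite rank, and let $\bar r:\Phi\to\cG_N(k)$ meet both components. Let $\bT$ be a complete Noetherian local $\cO$-algebra with a conjugate self-dual determinant lifting that of $\bar r$. Let $\mathcal T$ classify the lifts of $\bar r$ with this determinant. Then a component of $\Spec\mathcal T$ containing an absolutely irreducible point dominates a component of $\Spec\bT$, and its dimension is larger by $N^2$.
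\end{lem}
\begin{proof}
The ring $\mathcal T$ is a completed local ring of the finite type $\bT$-scheme of representations of the discrete free group with the given determinant and multiplier. The absolutely irreducible locus of this scheme is smooth over $\bT$ of relative dimension $N^2$. Indeed, the representations form a $\PGL_N$-torsor \cite[Cor.~2.23]{Ch}, the pairings form a $\mathbb G_m$-torsor, and the sign of a pairing is locally constant. The dimension formula and the excellence of $\bT$ give the result.
\end{proof}

\subsection{A starting point}

\begin{thm}[Barnet-Lamb--Gee--Geraghty--Taylor]\label{thm:dwork}
Let $\bar\rho:G_F\to\GSp_N(k)$ have multiplier $\omega^{1-N}$. There is a totally real $F'/F$, linearly disjoint from a given finite extension, over which $\bar\rho^{\mathrm{ss}}$ arises from an ordinary, essentially self-dual cuspidal representation $\pi$ of weight $0$. Moreover, $\pi$ is a twist of Steinberg at the places above $p$.
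\end{thm}

This is \cite[Thm.~3.1.2]{BLGGT}, which does not require irreducibility. The last assertion is shown in its proof, and is the reason that $\pi$ is ordinary.

\begin{prop}\label{prop:start}
Let $\bar\rho$ be as above and semisimple. Over a totally real extension, linearly disjoint from a given one, $\bar\rho^\pol$ has a pro-automorphic lift with Zariski dense image in $\PGL_N$.
\end{prop}
\begin{proof}
Twist $\pi$ so that its Galois representation $\rho$ has multiplier $\epsilon^{1-N}$. By local--global compatibility at $p$, the semisimple representation $\rho$ is indecomposable on every open subgroup, so it is strongly irreducible. It is symplectic by \cite{BC2}. After enlarging $E$, we can conjugate it to reduce to $\bar\rho$. After a solvable base change, $\rho^\pol$ is pro-automorphic.

By Lemma \ref{lem:frame}, $\rho^\pol$ lies in an irreducible family of lifts dominating a component of $\Lambda^+$. This family factors through $G_F$ and is triangular, since this holds at its generic point by \eqref{eq:prod}. By Baire's theorem, it has a point that is irreducible on $H$ and at which the characters $\psi_{v,i}/\psi_{v,N}$, for $i<N$, are multiplicatively independent. At this point, the connected projective monodromy group is irreducible and has rank $N-1$. It is therefore $\PGL_N$.
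\end{proof}

\section{Deforming a reducible representation}\label{sec:deform}

In this section, $W$ satisfies (1)--(3) of Theorem \ref{thm:B}, and $d=[F:\Q]\geq2$. We assume that $H^2(G_{F,S},W^\vee(1))\ne0$.

The Hodge--Tate weights of $W$ are distinct and lie strictly between $0$ and $m$. Thus $m\geq w+1\geq3$. Also $W$ is pure of weight $m$, so its Frobenius eigenvalues at any $v\nmid p$ have weight at least $m-w+1>0$. Hence $H^0(G_v,W)=0$ for all finite $v$. Poitou--Tate duality now gives a class
\[
0\ne y\in H^1(G_{F,S},W)\quad\text{that is trivial at all }v\mid p.
\]
We enlarge $S$ to contain the places ramified in $K$.

\subsection{Cohomology calculations}

Choose a self-dual lattice in $W$ with semisimple reduction, and put
\[
r_0=(1\oplus W\oplus\epsilon^{-m})^\pol.
\]
This is ordinary, with the summands in the order written. Let $\mathfrak b_v\subset\g=\ad r_0$ be the stabilizer of the flag at $v$. The cocharacter $\lambda(u)=\diag(u,1,\dots,1,u^{-1})$ centralizes $r_0$ and grades $\g$. We have $\g_i=\g_{-i}^\vee$ and
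\[
\g_0=\ad W^\pol\oplus E\oplus E(\delta),\qquad \g_{-1}=W\oplus W(\delta),\qquad\g_{-2}=E(\epsilon^{-m}\delta^{m+1}).
\]
Write $H^i_\triangle(\g)$ for the cohomology of the fibre of
\[
C^\bullet(G_{F,S},\g)\longrightarrow\bigoplus_{v\mid p}C^\bullet(G_v,\g/\mathfrak b_v),
\]
and $h^i_\triangle$ for its dimension. We use the same notation for the graded pieces. These groups give the tangent and obstruction spaces for triangular deformations. Note that $h^0_\triangle(\g)=h^0_\triangle(\g_0)=1$.

\begin{lem}\label{lem:coh}
We have
\begin{enumerate}[leftmargin=2em]
\item $h^1_\triangle(\g)-h^2_\triangle(\g)=(w+2)d+1$;
\item $h^1_\triangle(\g_0)\leq(w+2)d-1$;
\item $h^1_\triangle(\g_{-2})=h^2_\triangle(\g_{-2})=0$, and $h^1_\triangle(\g_2)>0$.
\end{enumerate}
\end{lem}
\begin{proof}
By weights, $H^0(G_F,\g(1))=0$, so $h^3_\triangle(\g)=0$. The Euler characteristic formulas then give (1).

Newton and Thorne prove that $H^1_f(F,\ad W^\pol)=0$ \cite[Thm.~A]{NT}. Their hypothesis of enormous image holds because $W$ is strongly irreducible and regular. By purity, $H^1_f=H^1_g$ here. A triangular first-order deformation of $W^\pol$ with constant inertial characters is de Rham, because the weights increase strictly. Hence $h^1_\triangle(\ad W^\pol)\leq wd$. The rest of $\g_0$ contributes $\Hom(G_{K,S},E)$. This has dimension at most $2d-1$, since $K$ has a unit of infinite order. This proves (2).

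The character $\g_{-2}^\vee(1)$ is totally even, so its $H^1$ vanishes by Soul\'e's theorem. Poitou--Tate duality gives $h^2_\triangle(\g_{-2})=0$. The Euler characteristic formulas then give $h^1_\triangle(\g_{-2})=0$ and $h^1_\triangle(\g_2)\geq d$.
\end{proof}

\subsection{An irreducible family}

\begin{prop}\label{prop:family}
There is a triangular deformation of $r_0$ over a complete Noetherian local $E$-domain whose generic fibre is absolutely irreducible on every open subgroup.
\end{prop}
\begin{proof}
Let $R^\square$ be the ring of framed triangular deformations of $r_0$ to Artinian $E$-algebras. By Lemma \ref{lem:coh}(1), it has a presentation in which the variables outnumber the relations by at least $(w+2)d+\dim\g$.

Fix a Frobenius element $\sigma\notin G_K$. By purity, $\sigma-1$ is invertible on $\g_i$ for $i\ne0$. We impose two sets of equations.
\begin{itemize}[leftmargin=2em]
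\item We require $r(\sigma)$ to centralize $\lambda$. This takes $\dim\g-\dim\g_0$ equations.
\item We set to zero enough entries in the diagonal blocks of matrices $r(g)r_0(g)^{-1}-1$ to kill all tangent vectors valued in $\g_0$. This takes $h^1_\triangle(\g_0)+\dim\g_0-1$ equations.
\end{itemize}
By Lemma \ref{lem:coh}(2), the quotient $R$ has at least two more variables than relations. Its punctured spectrum is therefore connected \cite[XIII, 2.1]{SGA2}.

Write $r|_{G_K}$ in $3\times3$ block form. Let $Z_+\subset\Spec R$ be the locus where the blocks $(2,1)$ and $(3,2)$ vanish. Let $Z_-$ be the locus where the blocks $(1,2)$, $(2,3)$ and $(1,3)$ vanish. A tangent vector to $Z_+\cap Z_-$ is a cocycle in $\g_{-2}$ that vanishes at $\sigma$. It is zero by Lemma \ref{lem:coh}(3). So $Z_+\cap Z_-$ is the closed point.

Each of $Z_+$ and $Z_-$ contains a curve. For $Z_+$, take $(1+uz)r_0$ over $E[[u]]$, where $z$ is a nonzero cocycle in $\g_2$ with $z(\sigma)=0$. For $Z_-$, we extend $y$ to a cocycle valued in the lower unipotent radical that is trivial above $p$. The obstruction lies in $H^2_\triangle(\g_{-2})=0$. Normalize this cocycle to be trivial at $\sigma$, and conjugate it by $\lambda(u)^{-1}$.

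By connectedness, some point $x$ lies outside $Z_+\cup Z_-$. The algebra spanned by $r_x(G_K)$ contains the three block idempotents, which are polynomials in $r_x(\sigma^2)$. It contains the whole middle diagonal block, by Nakayama's lemma. The polarization exchanges $(2,1)$ with $(3,2)$, and $(1,2)$ with $(2,3)$. Thus $(2,1)$ and $(3,2)$ are nonzero. So is either $(1,3)$, or both of $(1,2)$ and $(2,3)$. No proper sum of blocks is stable, and $r_x$ is absolutely irreducible.

On an open normal subgroup, the summands of $r_x$ are again sums of blocks, and $G_K$ permutes their determinants transitively. Their specializations at $r_0$ are distinct and $G_K$-invariant. So there is only one summand.
\end{proof}

Let $C$ be the image, in this domain, of the universal $\cO$-algebra for lifts of $\bar r_0$ and of its characters $\bar\psi_{v,i}$. It is a complete Noetherian local domain carrying a triangular family, and $r_0$ is one of its $\cO$-points.

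\begin{lem}\label{lem:classical}
There is a smooth closed point of $\Spec C[1/p]$ at which the derived group of the connected monodromy group is $\SL_{w+2}$, $\mathrm{SO}_{w+2}$ or $\mathrm{Sp}_{w+2}$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:strong}, the points $p$-adically near $r_0$ and outside a proper Zariski closed set are strongly irreducible.

Up to conjugacy, $\GL_{w+2}$ has finitely many connected irreducible subgroups $G$ containing the scalars. For each, the characteristic polynomials of its normalizer form a closed set $\Xi_G$. Modulo scalars, the monodromy group of $r_0$ contains the image of $\lambda$. So if $r_0(G_K)$ maps into $\Xi_G$, then $\operatorname{Lie}G$ contains a conjugate of $\diag(1,0,\dots,0,-1)$. By a theorem of Kostant \cite[Thm.~1.2]{Katz}, $G$ is then of one of the three stated types. Each other $G$ can thus occur only on a proper closed subset.
\end{proof}

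\section{Joining two representations}\label{sec:interp}

\subsection{The lifting theorem}\label{subsec:setup}

Let $N\geq4$ be even. Let $\bar\rho:G_F\to\GSp_N(k)$ have multiplier $\omega^{1-N}$, and put $\bar r=\bar\rho^\pol$. Assume that $K\not\subset F(\bar\rho,\zeta_p)$.

Fix $\bar g\in\bar\rho(G_{K(\mu_{p^\infty})})$ with $s\geq2$ distinct eigenvalues, all in $k$, whose multiplicities are not all divisible by $p$. By Hensel's lemma, a lift $g$ of $\bar g$ has idempotents $e_1(g),\dots,e_s(g)$ attached to these eigenvalues.

\begin{defn}
A lift $r$ of $\bar r$ is \emph{large} if its connected projective monodromy group $G^0$ is irreducible and, for every $g\in r(G_{K(\mu_{p^\infty})})$ lifting $\bar g$, the $G^0$-conjugates of $e_1(g),\dots,e_s(g)$ span $M_N$.
\end{defn}

If $G^0=\PGL_N$, this holds in any characteristic. Indeed, the span contains $\mathfrak{sl}_N$ and an element of nonzero trace.

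\begin{thm}\label{thm:lift}
Let $r$ and $r'$ be triangular lifts of $\bar r$ to $\cO$, unramified outside a finite set $S_0$. Assume that $r$ is large, and that $r'$ is pro-automorphic with Zariski dense image in $\PGL_N$. Then there are a totally real extension $L/F$, a level over $L$, and an integer $\nu$ with the following property. Every triangular lift $r_1$ to $\cO$ that is unramified outside $S_0$ and congruent to $r$ modulo $\varpi^\nu$ is pro-automorphic over $L$ of that level.
\end{thm}

The proof occupies this section and the next.

\subsection{Special cocycles}

Let $B=(\cO\times_k\cO)[[t]]$, with maximal ideal $\m$. Let $\Gamma\subset\cG_N(B)\times\Z_p^\times$ be the closed subgroup generated by the image of $((r,r'),\epsilon)$ and the elementary matrices $1+tE_{ij}$ with $i\ne j$. It is topologically finitely generated. It is the semidirect product of the image of $G_F$ with the kernel $\Gamma_1$ of reduction modulo $t$.

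Let $\Gamma^0=\Gamma\cap\GL_N(B)$, and let $\Omega\subset\Gamma^0$ be the coset of lifts of $\bar g$. The largeness condition holds for $\Omega$ at every non-closed point of $\Spec B$. The two points with $t=0$ are $r$ and $r'$, and at the others $\Gamma_1$ is Zariski dense in $\PGL_N$.

Put $T=M_N(B)(1)$, with the twisted adjoint action. A cocycle $\kappa$ valued in $T\otimes_BX$ is \emph{special} if
\[
\tr(e_i(g)\kappa(g))=0\quad\text{for all }i\text{ and all }g\in\Omega.
\]
We use the same term for a group mapping to a quotient of $\Gamma$, letting $g$ run over the elements that map into the image of $\Omega$. Coboundaries are special.

\begin{lem}\label{lem:field}
Let $X$ be an algebraic closure of the residue field of a non-closed point of $\Spec B$. Then every special cocycle $\kappa:\Gamma\to T\otimes X$ is the coboundary of a unique element.
\end{lem}
\begin{proof}
Uniqueness holds because $\Gamma$ acts on the scalars by $\delta\epsilon\neq1$.

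Let $H$ be the Zariski closure of $\{(\kappa(g),g):g\in\Gamma^0\}$ in $M_N\rtimes\PGL_N$, and let $U$ be the identity component of $H\cap M_N$. Consider the pairs $(u,g)\in H$ such that $u$ is orthogonal to $s$ idempotents that are polynomials in $g$ and whose $G^0$-conjugates span $M_N$. These pairs form a constructible set containing the image of $\Omega$. This set therefore contains a dense open subset of a component of $H$, and so of some coset of $U$. For fixed $g$ there are finitely many such idempotents, so one tuple of them is orthogonal to all of $U$. Since $U$ is $G^0$-stable, $U=0$.

It follows that $H^0$ is semisimple, so its tori are dense in it. An element $(u,g)$ of a torus fixes a point of the affine space $M_N$, and hence $\tr(ug)=0$. Thus the deformation $g\mapsto(1+\varepsilon\kappa(g))g$ over the dual numbers has constant trace on a subgroup $\Gamma'$ of finite index in $\Gamma^0$. By irreducibility, it is trivial there.

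Subtracting a coboundary, we may assume that $\kappa|_{\Gamma'}=0$. For $\gamma\in\Gamma$, the value $\kappa(\gamma)$ is then fixed by $\Gamma'\cap\gamma\Gamma'\gamma^{-1}$, so it is scalar. Some $e_i$ has nonzero trace, so $\kappa$ vanishes on $\Omega$. It therefore factors through $(\bar r,\epsilon)(G_F)$. Since $K\not\subset F(\bar\rho,\zeta_p)$, this group has a central element on which $\delta\epsilon=-1$. So $\kappa$ is a coboundary.
\end{proof}

Let $\mathcal J$ consist of the ideals $\m^i$ together with two quotients of $B$: the copy of $\cO$ belonging to $r'$, and $k[[t]]$. Write $J^\vee$ for the Pontryagin dual of $J$.

\begin{lem}\label{lem:uniform}
There are integers $c'>c>0$ with the following property. Let a profinite group surject onto the image of $\Gamma$ in $\cG_N(B/\m^{c'})\times\Z_p^\times$. Let $X=J^\vee$ with $J\in\mathcal J$, and let $\kappa$ be a special cocycle of this group valued in $T\otimes X[\m^{c+1}]$. Then $\m^c$ kills $\kappa-\partial u$ for some $u\in T\otimes X[\m^{c'}]$.
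\end{lem}
\begin{proof}
By largeness, the $e_i(g)$ with $g\in\Omega$ span a submodule containing $\m^aM_N(B)$ for some $a>0$.

Since $\Gamma$ is finitely generated, its special cocycles in $T\otimes X$ are given by $\Hom_B(Y,X)$ for a finite $B$-module $Y$. The coboundary map corresponds to a map $Y\to T^*=\Hom_B(T,B)$. By Lemma \ref{lem:field}, this is bijective on every non-closed fibre. As $T^*$ is free, its kernel and cokernel have finite length. Let $\m^b$ kill the cokernel.

There is an $a'$ such that
\[
\ker(Y\otimes J\to T^*\otimes J)\cap\m^{a'}(Y\otimes J)=0\qquad\text{for all }J\in\mathcal J.
\]
Indeed, these kernels are killed by a fixed power of $\m$, and we can apply the Artin--Rees lemma over the Noetherian ring $\bigoplus\m^i$. Dually, every special cocycle of $\Gamma$ in $T\otimes J^\vee$ is a coboundary plus a cocycle killed by $\m^{a'}$.

Put $c=a+a'$ and $c'=c+1+b$. Let $h$ lie in the kernel of the given surjection. Then $\kappa(hg)=\kappa(h)+\kappa(g)$, so $\kappa(h)$ is orthogonal to every $e_i(g)$ and is killed by $\m^a$. Hence $\kappa$ induces a special cocycle of $\Gamma$ with coefficients in $X/X[\m^a]=(\m^aJ)^\vee$. Write this as $\partial u$ plus a cocycle killed by $\m^{a'}$. Then $\m^{a'+1}u$ is invariant, so it is killed by $\m^b$. Any lift of $u$ to $T\otimes X$ has the required property.
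\end{proof}

\subsection{An approximate path}\label{subsec:approx}

Let $x'$ and $\p$ be the points of $\Spec B$ defined by the two quotients in $\mathcal J$. Choose $\gamma_1\in\Gamma$ with $\delta(\gamma_1)=1$ and $\omega(\gamma_1)\neq1$ that has no fixed vector on $T$ at either point. This is possible by Zariski density: arrange it first at $x'$, and then multiply by an element of $\Gamma_1$. Choose $\nu\geq c+c'$ so large that this property depends only on the action of $\gamma_1$ on $T/\m^{\nu-c}T$.

Let $P_1$ be the image of $\Gamma_1$ modulo $t\m^\nu$. It is a finite $p$-group. Let $F_1/F$ be a finite Galois extension that contains $K(\zeta_p)$ and trivializes $(r,r')$ modulo $\m^\nu$. Then $\Gal(F_1/F)$ acts on $P_1$.

By Shafarevich's theorem, a split embedding problem with finite nilpotent kernel over a number field has a surjective solution \cite[\S IX.6]{NSW}. Applying this to $P_1\times P_1$ gives two solutions for $P_1$ that are linearly disjoint over $F_1$. At least one of them, say $F_2$, is linearly disjoint from the $\Z_p$-extension $F_1(\mu_{p^\infty})$ of $F_1$. Let $\xi:G_F\to P_1$ be its cocycle. For any $r_1$ as in Theorem \ref{thm:lift}, we obtain a homomorphism
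\[
\mathbf r_\nu=\xi\cdot(r_1,r'):G_F\longrightarrow\cG_N(B/t\m^\nu).
\]
Modulo $\m^\nu$, it does not depend on $r_1$, and $(\mathbf r_\nu,\epsilon)$ has the same image as $\Gamma$.

We next choose a solvable totally real $L/F$ of even degree, linearly disjoint from $F_2(\mu_{p^\infty})$. Let $S$ now denote its places above $p$, above $S_0$, and above the places ramified in $F_2$. By taking large enough completions, we arrange the following at each $v\in S$.
\begin{itemize}[leftmargin=2em]
\item The place $v$ splits completely in $F_2L$.
\item If $v\nmid p$, then $q_v-1$ is divisible by a power of $p$ exceeding $N$. Every characteristic zero lift of $\bar r$ defined on $G_F$ is unipotent on $I_v$.
\item If $v\mid p$, then $[L_v:\Q_p]>N(N-1)/2+1$, and the torsion in $\cO_{L_v}^\times$ has trivial norm to the completion of $F$.
\end{itemize}
Finally, choose a place $v_1\notin S$ whose Frobenius is close to $\gamma_1$. The level in Theorem \ref{thm:lift} will be Iwahori at $v_1$ and at the places of $S$ prime to $p$, and hyperspecial elsewhere. From now on, $r_1$ is fixed.

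\subsection{Newton's method}

Let $G_{L,S}$ act through $(\mathbf r_\nu,\epsilon)$. The action on the modules $T\otimes X$ with $\m^{c+1}X=0$, and all cocycles in these modules, factor through one finite quotient $\overline G$. We take $\overline G$ large enough to determine $\mathbf r_\nu$ modulo $\m^{c+1}$.

For each $j\geq\nu$, choose a set $Q_j$ of places $q\notin S\cup\{v_1\}$ that split in $KL$ and have norm $1$ modulo $p^{j+c'}$. We require their Frobenius elements $\phi_q$ to map bijectively onto the image in $\overline G$ of the elements lying over $\Omega$. The size $|Q|$ of $Q_j$ does not depend on $j$. Let $\tau_q$ generate the pro-$p$ tame inertia at $q$. We impose on lifts the Taylor--Wiles condition
\begin{equation}\label{eq:TW}
\mathbf r(\tau_q)=\sum_i\delta_{q,i}\,e_i(\mathbf r(\phi_q))\qquad\text{with scalars }\delta_{q,i}.
\end{equation}

Write $H^1_Q(X)$ for the dual Selmer group in $H^1(G_{L,S\cup Q_j},T\otimes X)$. It has no condition at $S$. At $q\in Q_j$, the block diagonal part of a cocycle $\kappa$ must vanish on inertia, and $\tr(e_i\kappa(\phi_q))=0$ for all $i$. The off-diagonal blocks have no local cohomology. If $\m^{c+1}X=0$, the dual Selmer cocycles are exactly the special cocycles of $G_{L,S}$.

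\begin{prop}\label{prop:newton}
For each $j\geq\nu$, there is a lift $\mathbf r_j:G_{L,S\cup Q_j}\to\cG_N(B/t\m^j)$ such that
\begin{enumerate}[leftmargin=2em]
\item $\mathbf r_j\equiv\mathbf r_\nu\pmod{t\m^{\nu-c}}$;
\item for $v\in S$, we have $\beta_v^{-1}\mathbf r_j|_{G_v}\beta_v=(r_1,r')|_{G_v}$ for some $\beta_v\equiv1\pmod t$;
\item condition \eqref{eq:TW} holds at $Q_j$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that we have such a lift modulo $t\m^i$, with $\nu\leq i<j$. Put $J=t\m^{i-c}$ and $X=J^\vee$. Then $J^2\subset\m^{c'}J$. We reduce the lift and the $\beta_v$ modulo $J$, and try to lift them to $B/\m^{c'}J$.

Local lifts exist. At $S$ they are constant, and at $Q_j$ we lift the blocks of Frobenius and the scalars $\delta_{q,i}$. By obstruction theory and Poitou--Tate duality \cite[\S\S2.2--2.3]{CHT}, the obstruction is therefore a linear form $o$ on $H^1_Q(X[\m^{c'}])$. For $a\leq c'$, its pullback to $H^1_Q(X[\m^a])$ is the obstruction to lifting to $B/\m^aJ$.

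By hypothesis, this pullback vanishes for $a=c$. By Lemma \ref{lem:uniform}, the groups for $a=c$ and $a=c+1$ have the same image in the group for $a=c'$. Hence a lift exists modulo $\m^{c+1}J=t\m^{i+1}$.
\end{proof}

\begin{lem}\label{lem:bounded}
Let $D$ be one of the two quotients in $\mathcal J$, with uniformizer $\pi$, and let $X=D^\vee$. For $j$ large relative to $i$, the group $H^1_Q(X[\pi^i])$ formed with $\mathbf r_j$ has length bounded independently of $i$ and $j$.
\end{lem}
\begin{proof}
Let $\mathcal Z_i$ be the module of dual Selmer cocycles with coefficients in $X[\pi^i]$. Given $\kappa\in\mathcal Z_i$ with $i>c$, apply Lemma \ref{lem:uniform} to $\pi^{i-c-1}\kappa$, and divide the resulting element by $\pi^{i-c-1}$. We obtain $u\in T\otimes X[\pi^{i+c'}]$ with $\kappa-\partial u\in\mathcal Z_{i-1}$. By induction,
\[
\mathcal Z_i\subset\mathcal Z_c+\partial(T\otimes X[\pi^{i+c'}]).
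\]
So the length is at most $\operatorname{length}\mathcal Z_c+N^2c'$, and $\mathcal Z_c$ does not depend on $j$.
\end{proof}

\section{Patching}\label{sec:patch}

\subsection{Local deformation rings}

Let $\Lambda$ be the component of $\Lambda^+$ on which the inertial characters are trivial on torsion. It is a power series ring over $\cO$ in $N[L:\Q]$ variables. Both $r_1$ and $r'$ lie on it. For $v\mid p$, let $R_v$ be the corresponding component of the triangular lifting ring $R_v^\triangle$ of \cite[\S3.3.2]{Th15}.

A \emph{type} $\chi$ assigns to each other $v\in S$ characters $\chi_{v,1},\dots,\chi_{v,N}$ of $k(v)^\times$ of $p$-power order. Let $R_v$ classify the lifts on which inertia has characteristic polynomial $\prod_i(X-\chi_{v,i})$. We use two types: the trivial type $1$, and a type $*$ whose characters at each place are pairwise distinct.

Let $R^\chi_\loc$ be the completed tensor product of the $R_v$. By \cite[Prop.~3.1]{Tay}, \cite[Prop.~3.14]{Th15} and \cite[Lem.~3.3]{BLGHT}, we have the following.
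\begin{enumerate}[label=(L\arabic*),leftmargin=3em]
\item The ring $R_\loc^\chi$ is equidimensional of dimension $1+N^2|S|+\frac{N(N+1)}2[L:\Q]$. Its generic points have characteristic zero, and $R^1_\loc/\varpi=R^*_\loc/\varpi$.
\item The scheme $\Spec R^*_\loc$ is irreducible.
\item Each prime of $R^1_\loc$ that is minimal over $\varpi$ contains a unique minimal prime.
\end{enumerate}

\subsection{The patched objects}

At $q\in Q_j$, take the parahoric subgroup whose blocks are the eigenvalue multiplicities of $\bar g$. The determinants of the blocks map it onto $(\Z/p^j)^s$, and we take the kernel as the level. Form the Hida module with the characters $\chi$ at the Iwahori places of $S$. Localize it at $\bar r$ and tensor it with $\Lambda$.

The commutative Hecke algebra of the Levi subgroup at $q$ acts on this module, through the Jacquet module (cf.\ \cite[\S5]{Th12}). Let $M_j^\chi$ be the summand on which the $i$-th block has only the $i$-th residual eigenvalue. By (H1), it is free over $\Lambda[\Delta_j]$, where $\Delta_j=(\Z/p^j)^{s|Q|}$. Moreover, $M^1_j/\varpi=M^*_j/\varpi$.

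Suppose that a classical $\pi$ contributes to $M_j^\chi$. Then $\pi_q$ embeds in an induction $\pi_1\times\dots\times\pi_s$ of twists of spherical representations. The factors have distinct residual eigenvalues, and $q$ has norm $1$ modulo $p$. So they are unlinked, the induction is irreducible, and it contributes one line to the summand. We deduce two facts from (H2).
\begin{itemize}[leftmargin=2em]
\item The element $\tau_q-\sum_i\delta_{q,i}e_i(\phi_q)$ is null, where the $\delta_{q,i}$ are the diamond operators.
\item Each unramified Hecke operator has the same characteristic polynomial over $\Lambda$ on $(M_j^\chi)_{\Delta_j}$ as on the module $M^\chi_\emptyset$ formed without $Q_j$.
\end{itemize}
In particular, the rank of $M_j^\chi$ over $\Lambda[\Delta_j]$ does not depend on $j$.

Let $G_j$ be the Galois group over $L$ of the maximal pro-$p$ extension of $KL(\bar\rho,\zeta_p)$ unramified outside $S\cup Q_j\cup\{v_1\}$. Define $G_\emptyset$ similarly. Then $G_j$ is generated by the $\tau_q$ and by lifts of generators of $G_\emptyset$. So we can fix a free profinite group $\Phi$ of finite rank with surjections onto all the $G_j$. Among its letters we include the $\phi_q$, the $\tau_q$, and fixed generators of $G_v$ for $v\in S\cup\{v_1\}$. We also fix bases of the $M_j^\chi$ that agree modulo $\varpi$.

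By compactness, we may pass to a subsequence along which the following converge:
\begin{itemize}[leftmargin=2em]
\item the kernels of $\Phi\to G_j$, in every finite quotient of $\Phi$;
\item the maps $\Phi\to G_\emptyset$;
\item the lifts $\mathbf r_j$, together with the $\beta_v$;
\item the matrices by which the coefficients of the determinants act on the $M_j^\chi$.
\end{itemize}
For the last item, recall that a finitely generated profinite group has finitely many determinants of dimension $N$ over a given finite ring \cite[Prop.~2.38]{Ch}.

Let $G_\infty$ be the quotient of $\Phi$ by the limit of the kernels. Put $S_\infty=\Lambda[[\Z_p^{s|Q|}]]$. We obtain finite free $S_\infty$-modules $M^\chi_\infty$ that agree modulo $\varpi$. The limit matrices generate a finite, torsion-free $S_\infty$-algebra $\bT_\infty^\chi$ carrying a determinant, which factors through $G_\infty$.

Let $P$ be the $S_\infty$-algebra classifying lifts $\mathbf r$ of $\bar r|_\Phi$ together with matrices $\beta_v$ lifting $1$, for $v\in S$. Let $Z^\chi\subset\Spec P$ be the closed set where the determinant of $\mathbf r$ comes from $\bT_\infty^\chi$. Since $M^1_\infty/\varpi=M^*_\infty/\varpi$, the sets $Z^1$ and $Z^*$ have the same special fibre.

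Let $R^\chi_\infty$ be the quotient of $P$ defined by the following conditions:
\begin{itemize}[leftmargin=2em]
\item $\mathbf r$ factors through $G_\infty$, is unramified at $v_1$, and satisfies \eqref{eq:TW};
\item the lifts $\beta_v^{-1}\mathbf r|_{G_v}\beta_v$ define a point of $R^\chi_\loc$.
\end{itemize}
The limit of the $\mathbf r_j$ is a map $R^1_\infty\to B$ under which $R^1_\loc$ lands in the constants $\cO\times_k\cO$. We use it to regard $x'$ and $\p$ as points of $\Spec P$. Both points are absolutely irreducible, by Proposition \ref{prop:newton}(1) and Nakayama's lemma. The map $P\to k[[t]]$ is surjective. Put
\[
f=N^2+s|Q|-\tfrac{N(N-1)}2[L:\Q].
\]

\begin{lem}\label{lem:bounds}
Let $x$ be $x'$ or $\p$.
\begin{enumerate}[leftmargin=2em]
\item The module of continuous differentials of $R^1_\infty$ over $R^1_\loc$ has rank at most $f$ at $x$.
\item Every component of $Z^\chi$ through $x$ lies in $\Spec R_\infty^\chi$ and has dimension $\dim R^\chi_\loc+f$.
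\end{enumerate}
\end{lem}
\begin{proof}
Over a given finite ring, the points of $R_\infty^1$ agree with the corresponding lifts of $G_j$ once $j$ is large. By the Euler characteristic formulas, the relative derivations into $D/\pi^i$ have length at most $fi+\operatorname{length}H^1_Q(X[\pi^i])$. Part (1) follows from Lemma \ref{lem:bounded}.

By Lemma \ref{lem:frame}, a component as in (2) has dimension
\[
\dim S_\infty+N^2(|S|+1)=\dim R_\loc^\chi+f.
\]
Its generic point $\eta$ lies over the generic point of $S_\infty$. So $\eta$ has characteristic zero, and its inertial characters are distinct. The representation at $\eta$ is absolutely irreducible and kills all null elements. It therefore factors through $G_\infty$, satisfies \eqref{eq:TW}, and is triangular by \eqref{eq:prod}. The conditions at the other places of $S$ involve only characteristic polynomials.

It remains to consider $v_1$. Let $\tau$ generate its pro-$p$ tame inertia, and let $\phi$ be a Frobenius. Let $I$ be the ideal generated by the entries of $\mathbf r(\tau)-1$ in the local ring of the component at $x$. The tame relation gives $(\operatorname{Ad}\mathbf r(\phi)-q_{v_1})(\mathbf r(\tau)-1)\equiv0$ modulo $\m_xI$. By the choice of $\gamma_1$, this operator is invertible. Hence $I=0$.
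\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
The scheme $\Spec B$ has two components, each isomorphic to $\Spec\cO[[t]]$. One joins $x'$ to $\p$, and the other joins $\p$ to $r_1$. We move along them in turn.

\smallskip\noindent\textbf{From $x'$ to $\p$.}
Since $r'$ is pro-automorphic, $x'\in Z^1$. By Lemma \ref{lem:bounds}(1), the completed local ring of $R_\infty^1$ at $x'$ is a quotient of $\widehat R^1_{\loc,x'}[[X_1,\dots,X_f]]$. By Lemma \ref{lem:bounds}(2), the pullback of $Z^1$ contains a whole component of this power series ring. Every component contains the fibre over the closed point of $\widehat R^1_{\loc,x'}$.

The first component of $\Spec B$ is constant at $S$, so its completion $\Spec E[[t]]$ at $x'$ maps into this fibre. Hence its generic point lies in $Z^1$, and so does $\p$.

\smallskip\noindent\textbf{Through $\p$.}
The point $\p$ has characteristic $p$, so it also lies in $Z^*$. It lies over the maximal ideal $\m_\loc$ of $R^\chi_\loc$. Choose $u\in P$ mapping to $t\in k[[t]]$. By Lemma \ref{lem:bounds}(1), $f-1$ elements of $\p$ generate it locally in $R_\infty^\chi/\m_\loc$. These choices give surjections
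\[
\widetilde R^\chi:=R^\chi_\loc[[u]][1/u]^\wedge[[X_1,\dots,X_{f-1}]]\twoheadrightarrow\widehat R^\chi_{\infty,\p}
\]
that agree modulo $\varpi$. Here the completion on the left is $\m_\loc$-adic.

Primes of $R_\loc^\chi$ remain prime in $\widetilde R^\chi$. To see this, embed a domain quotient in a complete discrete valuation ring dominating it, and use the Gauss valuation. By flatness, (L2) and (L3) hold for $\widetilde R^\chi$. This ring is equidimensional of dimension $\dim R_\loc^\chi+f-1$. By Lemma \ref{lem:bounds}(2), the pullback of $Z^\chi$ is a nonempty union of components of $\Spec\widetilde R^\chi$.

For $\chi=*$, it is everything, by (L2). So the pullback of $Z^1$ contains the whole special fibre. Each component of $\Spec\widetilde R^1$ contains a generic point of the special fibre, and by (L3) no other component contains that point. Hence the pullback of $Z^1$ is all of $\Spec\widetilde R^1$.

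\smallskip\noindent\textbf{From $\p$ to $r_1$.}
We have shown that every prime of $R^1_\infty$ contained in $\p$ lies in $Z^1$. So the second component of $\Spec B$ maps into $Z^1$, and $r_1\in Z^1$. At $r_1$, all the $\delta_{q,i}$ equal $1$. Its system of eigenvalues therefore occurs in $M^1_\infty\otimes_{S_\infty}\Lambda$. By the equality of characteristic polynomials, it occurs in $M^1_\emptyset$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:B}}\label{subsec:proofB}

Suppose that $H^2(G_{F,S},W^\vee(1))\ne0$. This persists under finite extension of $F$, once $S$ is enlarged, because the class $y$ does. We may therefore assume that $F\ne\Q$. All extensions below are taken linearly disjoint from $K$ and from the fields cut out by $\omega$ and by the residual representations in use.

Choose $K\not\subset F(\overline W,\zeta_p)$, and let $r_C$ be the family over $C$ from \S\ref{sec:deform}. We may assume that the element $g$ of hypothesis (4) lies in $G_K$. Replacing it by a limit of the powers $g^{p^{a!}}$, we may assume that it lies in $G_{K(\mu_{p^\infty})}$.

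\smallskip\noindent\textbf{Step 1: a large point.}
Let $r$ be the point given by Lemma \ref{lem:classical}. We check the spanning condition for lifts of $\bar r_0(g)$. It is clear for $\SL_{w+2}$.

In the other two cases, a lift is a similitude. The adjoint $e\mapsto e^*$ permutes its idempotents by a map of the form $\alpha\mapsto\mu/\alpha$ on eigenvalues, so it fixes at most two. There are at least three idempotents, so some $e$ has $e\neq e^*$, and $e+e^*$ is not scalar. Thus $e$ has a nonzero component in each of the scalar, the skew-adjoint, and the traceless self-adjoint matrices. These are the pairwise non-isomorphic irreducible summands of $M_{w+2}$, except for $\mathrm{SO}_4$. In that case, $e$ has rank one and has a nonzero component in both ideals of $\mathfrak{so}_4$. In all cases, the conjugates of $e$ span.

\smallskip\noindent\textbf{Step 2: a symplectic residual representation.}
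If $m$ is odd, put $V=E$.

If $m$ is even, choose a large prime $\ell$. Choose a character $\bar\psi$ of $G_F$ of order $\ell$ that is ramified at a new place. Apply Theorem \ref{thm:dwork} to $\bar\psi\oplus\bar\psi^{-1}\omega^{-1}$, and move the resulting Hilbert modular form in its parallel weight Hida family. After extending $F$, we obtain a non-CM ordinary form with trivial character and even weight greater than $m+1$. Let $V$ be its Galois representation, with a lattice having semisimple reduction. We may arrange that $\bar\psi(g)$ has order $\ell$.

In the even case, $W$ is orthogonal and strongly irreducible, so $w\geq3$. By Goursat's lemma, the connected projective monodromy group of $r\otimes V^\pol$ is the product of those of the factors. Since $\ell$ is large, its idempotents are the tensor products of those of the factors. So the spanning condition persists, and the multiplicities are unchanged.

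In both cases, $(1\oplus W\oplus\epsilon^{-m})\otimes V$ is symplectic and ordinary, of some dimension $N$. After a Tate twist, which we suppress, its multiplier is $\epsilon^{1-N}$. Its reduction $\bar\rho$ is semisimple and satisfies the assumptions of \S\ref{subsec:setup}, and $r\otimes V^\pol$ is a large lift of $\bar\rho^\pol$.

\smallskip\noindent\textbf{Step 3: the contradiction.}
Extend $F$ again, so that Proposition \ref{prop:start} provides a lift $r'$. Apply Theorem \ref{thm:lift} to $r\otimes V^\pol$ and $r'$. The $E$-points of $C[1/p]$ near the smooth point $r$ are Zariski dense. Pro-automorphy of a fixed level is a closed condition. So the whole family $r_C\otimes V^\pol$ is pro-automorphic over $L$.

By (H3), the point $r_0\otimes V^\pol$ is classical. It comes from an automorphic representation of a definite unitary group, and such a representation is unitary. At an unramified split place $v$, we obtain a unitary spherical representation of $\GL_N(L_v)$. By the purity of $W$ and $V$, its Satake parameters have absolute values $q_v^a$, where $a$ takes exactly the values $-m/2$, $0$ and $m/2$.

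By Tadi\'c's classification \cite{Tad}, the exponents of a unitary spherical representation form a union of segments
\[
\{b+\tfrac{l-1}2,\ b+\tfrac{l-3}2,\ \dots,\ b-\tfrac{l-1}2\},\qquad|b|<\tfrac12.
\]
Since $m\geq3$, the segment containing $m/2$ also contains $m/2-1$. This lies strictly between $0$ and $m/2$, a contradiction. \qed

\subsection{Elliptic curves}\label{subsec:ell}

Write $H=H^1(A_{\overline F},\Q_p)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
By the K\"unneth formula, $H^i(A^r_{\overline F},\Q_p(n))$ is a sum of representations $(\Sym^aH)(b)$ with $b>a+1$. The case $a=0$ is Soul\'e's theorem. For $a\geq1$, this representation is $W^\vee(1)$, where $W=(\Sym^aH)(a+1-b)$.

The curve $A$ has no complex multiplication, so $W$ satisfies (1)--(3) of Theorem \ref{thm:B}. It becomes cuspidal automorphic over a totally real extension linearly disjoint from $F(A[p])$, by \cite[Thm.~5.4.1]{BLGGT}. As in \S\ref{subsec:proofB}, we may pass to this extension.

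For (4), take $g$ mapping to an element of order $3$ in $\SL_2(\F_p)$. Its eigenvalues $1,\zeta_3,\zeta_3^2$ on $\overline W$ have multiplicities $u,u',u'$, with $u'\geq1$ and $|u-u'|\leq1$. The polynomial in (4) thus has three roots, with multiplicities $u+2,u',u'$. The first two differ by $1$, $2$ or $3$, so they are not both divisible by $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kim}]
The graded pieces of $U_n$ are the pieces $\mathfrak l_i$, for $i\leq n$, of the free Lie algebra on $H(1)$. We have $\dim\mathfrak l_i\sim2^i/i$, and complex conjugation has trace $O(2^{i/2})$ on $\mathfrak l_i$. The subgroup $\mathrm{Fil}^0$ has dimension one.

For $i\geq2$, the piece $\mathfrak l_i$ is a sum of representations $\Sym^{i-2b}(H(1))(b)$ with $b\geq1$, and $b=1$ occurs once. By Theorem \ref{thm:A}, the summands with $b\geq2$ have no $H^2$. The summand with $b=1$ has $H^2$ of dimension $O(i)$. Indeed, its reduction has $O(i)$ constituents, drawn from a finite set of simple modules.

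The Euler characteristic formula now gives
\[
\dim H^1(G_{\Q,S},\mathfrak l_i)=\tfrac12\dim\mathfrak l_i+O(2^{i/2}).
\]
The global Selmer variety has dimension at most the sum of these numbers for $i\leq n$. The local one has dimension $\sum_{i\leq n}\dim\mathfrak l_i-1$, which is larger once $n$ is large.
\end{proof}

\end{document}
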